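\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\let\leq=\leqslant
\let\geq=\geqslant
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Compact groups\\ in which all Engel sequences are finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Engel sequence of a pair of elements $g,x$ of a group consists of the commutators $[g,x],\ [g,x,x],\ [g,x,x,x],\dots$. We prove that every Engel sequence in a compact (Hausdorff) group $G$ takes only finitely many values if and only if the quotient of $G$ by some term of its upper central series has finite exponent. Such a group has a closed locally finite normal subgroup $N$ of finite exponent with $G/N$ nilpotent, and $N$ can be chosen finite if $G$ is finitely generated. The same conclusions hold if the sequences are only assumed to take finitely many values outside a countable set depending on $g$.

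This extends the theorems of Khukhro and Shumyatsky on compact groups with finite or countable Engel sinks, where one set must absorb the sequences for all $x$ at once.
\end{abstract}
\maketitle

\section{Introduction}

For elements $g,x$ of a group $G$, put $[g,{}_0x]=g$ and $[g,{}_{n+1}x]=[[g,{}_nx],x]$. We call $[g,{}_1x],[g,{}_2x],\dots$ the \emph{Engel sequence} of the pair $(g,x)$ and write ${\mathscr S}(g,x)$ for the set of its terms. Engel groups are the groups in which every such sequence reaches $1$. They are known to be locally nilpotent when they are profinite (Wilson and Zelmanov \cite{wi-ze}) or, more generally, compact (Medvedev \cite{med}). All compact groups in this paper are Hausdorff.

Khukhro and Shumyatsky replaced the identity element here by a small set. A \emph{right Engel sink} of $g$ is a set which, for every $x\in G$, contains $[g,{}_nx]$ for all large $n$; \emph{left Engel sinks} are defined in the same way using $[x,{}_ng]$. The main theorem of \cite{ks-right} states that a compact group whose elements all have finite right Engel sinks is finite-by-(locally nilpotent). The left-hand analogue was obtained in \cite{ks-left}, and both theorems were later extended to countable sinks \cite{ks-cleft,ks-cright}.

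In all these results the sink of $g$ has to serve every $x$. We remove this uniformity and allow the finite set to depend on both $g$ and $x$. This amounts to asking that every Engel sequence be \emph{finite}, in the sense that ${\mathscr S}(g,x)$ is a finite set, or equivalently that $[g,{}_mx]=[g,{}_nx]$ for some $m<n$ depending on $g$ and $x$. In order to cover countable sinks at the same time, we work with a formally weaker condition.

\begin{definition*}
A group $G$ is \emph{weakly Engel} if one can assign to each $g\in G$ an at most countable set ${\mathscr C}(g)$ in such a way that either ${\mathscr S}(g,x)\setminus{\mathscr C}(g)$ is finite for all $g,x\in G$, or ${\mathscr S}(x,g)\setminus{\mathscr C}(g)$ is finite for all $g,x\in G$.
\end{definition*}

Groups with finite Engel sequences are weakly Engel, and so are the groups in each of the four theorems on sinks mentioned above. Let $\zeta_c(G)$ denote the $c$-th term of the upper central series of $G$.

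\begin{theorem}\label{t-main}
Let $G$ be a weakly Engel compact group, for example, a compact group in which all Engel sequences are finite. Then $G/\zeta_c(G)$ has finite exponent for some integer $c$. Furthermore, $G$ has a closed locally finite normal subgroup $N$ of finite exponent such that $G/N$ is nilpotent.
\end{theorem}

The first conclusion describes these groups exactly.

\begin{corollary}\label{c-equiv}
For a compact group $G$ the following are equivalent:
\begin{itemize}
\item[(a)] all Engel sequences in $G$ are finite;
\item[(b)] $G$ is weakly Engel;
\item[(c)] $G/\zeta_c(G)$ has finite exponent for some $c$;
\item[(d)] $G$ satisfies a law $[g,{}_mx]=[g,{}_nx]$ with $m<n$.
\end{itemize}
\end{corollary}

The subgroup $N$ in Theorem~\ref{t-main} need not be finite: an infinite Cartesian power of $S_3$ has finite Engel sequences but no open locally nilpotent subgroup. Nor can (c) be replaced by ``(finite exponent)-by-nilpotent'' or by ``nilpotent-by-(finite exponent)'', since the pro-$p$ wreath product $C_p\wr\Z_p$ and the infinite pro-$2$ dihedral group contain infinite Engel sequences. For finitely generated groups we do obtain a finite $N$. Under the hypotheses of Khukhro and Shumyatsky we find that all Engel sequences enter their finite subgroup within a fixed number of steps.

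\begin{corollary}\label{c-finite}
Let $G$ be a compact group.

{\rm (a)} If $G$ is weakly Engel and topologically finitely generated, then $G$ is finite-by-nilpotent.

{\rm (b)} If all elements of $G$ have countable right Engel sinks, or all have countable left Engel sinks, then there are a finite normal subgroup $N$ and an integer $m$ such that $[g,{}_mx]\in N$ for all $g,x\in G$.
\end{corollary}

Periodic compact groups are locally finite by the work of Wilson \cite{wil83} and Zelmanov \cite{ze92}, so their Engel sequences are finite too. For them Theorem~\ref{t-main} amounts to finiteness of the exponent. That special case was recently proved in \cite{exp}, and we claim no novelty for it; our proof does not use \cite{exp}.

In \S\,\ref{s-prop} we determine how a weakly Engel group acts on its abelian sections. The main technical work is in \S\,\ref{s-p}, which deals with pro-$p$ groups in which all tuples from certain open cosets generate nilpotent subgroups of bounded class. As in \cite{wi-ze}, we pass from identities on cosets to a Lie algebra and apply Zelmanov's theorem \cite{ze17}. The required ad-nilpotency is obtained by taking the tuples long enough and by using a weighted lower central series. Pronilpotent groups are treated in \S\,\ref{s-pn}. Profinite groups are treated in \S\,\ref{s-pf}, where we follow \cite{ks-cright} in using Thompson's theorem on coprime actions and the nonsoluble length; this part depends on the classification of finite simple groups. The proofs are completed in \S\,\ref{s-comp}.

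Subgroups and sections of compact groups are understood to be closed, and generation to be topological. In particular, $G^k$ is the closed subgroup generated by the $k$-th powers. A \emph{normal section of $G$ within $K$} is a quotient $X/Y$, where $Y\leq X\leq K$ and $X,Y$ are normal in $G$. Abelian normal sections are written additively, as right $\Z G$-modules, so that $[v,g]=v(g-1)$. Simple commutators are left-normed, and operators act on the right.

\section{Properties of Engel sequences}\label{s-prop}

The weak Engel property passes to subgroups and quotients, a fact we use freely. So does the conclusion of Theorem~\ref{t-main}. A compact group of finite exponent is profinite, and it is locally finite by \cite{ze92}. Together with Baer's theorem \cite[14.5.1]{rob} this gives the following.

\begin{lemma}\label{l-baer}
If $B$ is a finitely generated compact group and $B/\zeta_c(B)$ has finite exponent, then $B/\zeta_c(B)$ and $\gamma_{c+1}(B)$ are finite.
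\end{lemma}

\begin{lemma}\label{l-ln}
A weakly Engel pronilpotent group is locally nilpotent.
\end{lemma}

\begin{proof}
Every Engel sequence in a pronilpotent group converges to $1$. If two of its terms coincide, then it is eventually periodic and hence eventually trivial. Otherwise its terms are distinct, and all but finitely many of them lie in the corresponding set ${\mathscr C}(g)$. So the sets ${\mathscr C}(g)\cup\{1\}$ are all right Engel sinks or all left Engel sinks. A pronilpotent group in which every element has a countable right (or every element a countable left) Engel sink is locally nilpotent by \cite[Theorem~3.1]{ks-cright} and \cite[Theorem~3.1]{ks-cleft}.
\end{proof}

When all Engel sequences are finite, only the Wilson--Zelmanov theorem is needed in this proof.

\begin{lemma}\label{l-mod}
Let $V$ be an abelian normal section of a weakly Engel compact group $G$, and let $y\in G$.

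{\rm (a)} The ring $R$ of endomorphisms of $V$ generated by $y$ and $y^{-1}$ has finitely generated additive group.

{\rm (b)} There are positive integers $f,n$ such that $f(y-1)^n=0$ on $V$.

{\rm (c)} If $y$ induces an automorphism of finite order on $V$, then one can take $n=1$.
\end{lemma}

\begin{proof}
We may assume that $V\leq G$. For $v\in V$ and $n\geq 1$ we have $[v,{}_ny]=v(y-1)^n$ and $[y,{}_nyv]=-v(y-1)^n$. Hence there is a countable set $C\subseteq V$ such that $V$ is covered by the closed sets
$$
\{v\mid v(y-1)^n=u\}\quad\text{and}\quad\{v\mid v(y-1)^n=v(y-1)^{n+k}\},
$$
where $u\in C$ and $n,k\geq 1$. By the Baire category theorem one of them has an interior point. It follows that for some polynomial $\varphi(t)=(t-1)^n((t-1)^k-1)$ the kernel of $\varphi(y)$ is open. The finite quotient of $V$ by this kernel is annihilated by another polynomial in $y$ of the same form. Thus $y$ satisfies a monic polynomial over $\Z$ each of whose complex roots $\lambda\ne1$ has $|\lambda-1|=1$. The same is true of every power of $y$, including $y^{-1}$. This proves (a).

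Suppose that a ring homomorphism $R\to\mathbb C$ sends $y$ to $\lambda\ne 1$. Then $|\lambda-1|=|\lambda^{-1}-1|=1$, so $|\lambda|=1$ and $\lambda$ is a primitive sixth root of unity. But then $|\lambda^3-1|=2$, contrary to the property of $y^3$. Therefore $y-1$ is nilpotent in the finite-dimensional commutative algebra $\mathbb Q\otimes R$, which is (b). For (c), note that $t-1$ is the greatest common divisor of $t^e-1$ and $(t-1)^n$ in $\mathbb Q[t]$.
\end{proof}

\begin{lemma}\label{l-primes}
Let $G$ be a weakly Engel profinite group.

{\rm (a)} If $V$ is an elementary abelian normal section of $G$, then $G/C_G(V)$ is periodic.

{\rm (b)} Let $V=\prod_pV_p$ be a normal section, where each $V_p$ is an elementary abelian pro-$p$ group. Then $G/C_G(V_p)$ is a pro-$p$ group for all but finitely many primes $p$.

{\rm (c)} The group $G$ has no section of the form $\prod_{i=1}^\infty A_i$, where $A_i$ is a finite group without a normal $p_i$-complement and the primes $p_i$ are distinct.
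\end{lemma}

\begin{proof}
In (a), the ring $R$ of Lemma~\ref{l-mod} is finite for each $y\in G$.

(b) By Lemma~\ref{l-mod}(b) and Baire's theorem, there are $f,n$ and a coset $aU$ of an open normal subgroup such that $f(y-1)^n=0$ on $V$ for all $y\in aU$. Enlarging $f$ and $n$, we may assume this also for all $y$ in a transversal of $U$. Let $p$ be coprime to $f|G:U|$, and let bars denote images modulo $C_G(V_p)$. All the elements $y$ just mentioned have images of $p$-power order, and these images must lie in $\bar U$. Hence $\bar G=\bar U=\bar a\bar U$ consists of $p$-elements.

(c) By Frobenius' theorem \cite[10.3.2]{rob}, $A_i$ contains a $p_i$-subgroup $P_i$ and a $p_i'$-element $y_i\in N_{A_i}(P_i)$ acting nontrivially on $P_i$, and therefore on $P_i/\Phi(P_i)$. The group $\prod_iP_i\langle y_i\rangle$ would violate (b).
\end{proof}

\begin{lemma}\label{l-centre}
Suppose that a weakly Engel profinite group $G$ has a nilpotent normal subgroup $M$ of class $c$ such that $G/M$ has finite exponent. Then $G/\zeta_c(G)$ has finite exponent.
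\end{lemma}

\begin{proof}
Put $M_i=\gamma_i(M)$. We claim that for any $i$ and $k\geq1$ there is $k'\geq1$ with $[M_i^{k'},G]\leq M_{i+1}^k$. Using this for $i=c,c-1,\dots,1$ in turn, we obtain $M^e\leq\zeta_c(G)$ for some $e$, as required.

Let $V=M_i/M_{i+1}$. By Lemma~\ref{l-mod}(c), the ascending chain of closed subgroups $C_G(j!V)$ has union $G$. One of them is open by Baire's theorem, so a later one equals $G$. Thus $G$ centralizes $fV$ for some $f\geq 1$, and $T=[M_i,G]$ has exponent dividing $fk$ modulo $M_{i+1}^k$. Let $k'=c!fk$, so that $fk$ divides $\binom{k'}{j}$ for $1\leq j\leq c$. For $x\in M_i$ and $g\in G$ we have $x^g=xt$ with $t\in T$, and $\langle x,t\rangle'\leq T$. The Hall--Petrescu formula now gives $(xt)^{k'}\equiv x^{k'}$ modulo $M_{i+1}^k$. This proves the claim.
\end{proof}

\section{Pro-$p$ groups}\label{s-p}

In this section $n,c$ are positive integers, $p$ is a prime, and
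$$
d=(p+5)n.
$$
We consider a finitely generated pro-$p$ group $P$ with an open normal subgroup $K$ and elements $a_1,\dots,a_d$ such that, for all $x_1\in a_1K,\dots,x_d\in a_dK$,
\begin{itemize}
\item[(i)] $\langle x_1,\dots,x_d\rangle$ is nilpotent of class at most $c$;
\item[(ii)] each $(x_i-1)^n$ annihilates every abelian normal section of $P$ within $K$.
\end{itemize}
Our aim is to show that $P$ is virtually nilpotent. It is essential that $d$ does not depend on $c$. The key case is the following.

\begin{proposition}\label{p-fin}
Suppose that {\rm (i)} and {\rm (ii)} hold, and that there is a power $q$ of $p$ such that $x^q=1$ for all $x\in a_1K\cup\dots\cup a_dK$. Then $P$ is finite.
\end{proposition}

We shall use Zelmanov's theorem in the following form.

\begin{theorem}[\cite{ze17}]\label{t-z}
Let $L$ be a Lie algebra over a field, generated by a finite set $X$. If $L$ satisfies a polynomial identity and every commutator in the elements of $X$ (including these elements) is ad-nilpotent, then $L$ is nilpotent.
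\end{theorem}

\begin{proof}[Proof of Proposition~\ref{p-fin}]
Suppose that $P$ is infinite. The hypotheses pass to quotients, so we may assume that $P$ is just infinite. They are also preserved if we change the $a_i$ within their cosets or shrink $K$.

The groups $\langle x_1,\dots,x_d\rangle$ are finite of bounded order. Choose the $a_i$ so that $A=\langle a_1,\dots,a_d\rangle$ has the largest possible order; then $A\neq1$, since $K\ne1$. Take a central element $z$ of order $p$ in $A$ and write $z=w(a_1,\dots,a_d)$, where $w$ is a word without inverses. The normal closure $H=\langle z^P\rangle$ is open, so it is generated by finitely many conjugates $z_1,\dots,z_r$ of $z$. Shrink $K$ so that $K\cap A=1$. Each group $\langle x_1,\dots,x_d\rangle$ maps onto $AK/K\cong A$, and by maximality this map is an isomorphism. Therefore
\begin{equation}\label{e-central}
w(x_1,\dots,x_d)\ \text{ commutes with }\ x_1,\dots,x_d\qquad\text{for all }x_i\in a_iK.
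\end{equation}

Let $V$ be an abelian normal section within $K$. The equations $(a_1v)^q=a_1^q=1$ show that $1+a_1+\dots+a_1^{q-1}$ annihilates $V$. Hence $qV\leq V(a_1-1)$, and (ii) gives
\begin{equation}\label{e-exp}
q^nV=0.
\end{equation}

We now express \eqref{e-central} in terms of a group ring. Let $F$ be an abstract free group on $\xi_0,\xi_1,\dots$, and let $\Lambda$ be the integral group ring of the free product $A*F$. Let $\mathfrak a$ be the ideal of $\Lambda$ generated by all $\xi_i-1$. Let $\mathfrak n$ be the ideal consisting of the elements which, after any substitution of elements of $K$ for the $\xi_i$, annihilate all abelian normal sections within $K$.

\begin{lemma}\label{l-ring}
For any $g_1,\dots,g_n\in F$ we have $(z^{g_1}-1)\cdots(z^{g_n}-1)\in\mathfrak a^d+\mathfrak n$.
\end{lemma}

\begin{proof}
Fix $i$ and let $u=w(x_1,\dots,x_d)$, where $x_j\in a_jK$ and $x_i=a_i$. Let $V=X/Y$ be an abelian normal section within $K$, and let $v\in X$. Replacing $x_i$ by $a_iv$ changes $u$ into $uv'$ for some $v'\in X$. By \eqref{e-central}, $u$ commutes with $a_i$ and $uv'$ commutes with $a_iv$. In $V$ this reads $v(u-1)=v'(a_i-1)$. Thus $V(u-1)\leq V(a_i-1)$, and since $u$ commutes with $a_i$,
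$$
V(a_i-1)^j(u-1)\leq V(a_i-1)^{j+1}\qquad\text{for all }j\geq0.
$$
By (ii), any product of $n$ such factors $u-1$, with the same $i$, annihilates $V$.

For $I\subseteq\{1,\dots,d\}$ and $1\leq k\leq n$, let $u_{I,k}\in A*F$ be the value of $w$ whose $i$-th argument is $a_i^{g_k}$ if $i\in I$, and $a_i$ otherwise. Put $f_I=(u_{I,1}-1)\cdots(u_{I,n}-1)$. We have just seen that $f_I\in\mathfrak n$ if $I$ is a proper subset, while for $I=\{1,\dots,d\}$ we get the product in the statement. Write $a_i^{g_k}=a_i+\delta_{ik}$, where $\delta_{ik}\in\mathfrak a$, and expand. In the sum $\sum_I(-1)^{|I|}f_I$ a monomial cancels unless it contains, for each $i=1,\dots,d$, some factor $\delta_{ik}$. So this sum belongs to $\mathfrak a^d$.
\end{proof}

Next we construct a Lie algebra. Put $H_i=\gamma_i(H)$. As $H$ is generated by finitely many elements of order $p$, the factors $H_i/H_{i+1}$ are finite and elementary abelian. Choose $m$ with $H_m\leq K$, and then $l>m$ with $(p+1)^{l-m}>p^l$. Define weights
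$$
\omega_i=i\quad(1\leq i\leq m),\qquad \omega_i=m(p+1)^{i-m}\quad(m\leq i\leq l),\qquad\omega=\omega_l.
$$
The ratio $\omega_i/i$ is non-decreasing, so $\omega_i+\omega_j\leq\omega_{i+j}$ for $i+j\leq l$. By the choice of $l$,
\begin{equation}\label{e-weights}
p^{l-i}\omega_i<\omega\qquad\text{for }i<l.
\end{equation}
Let $D_t$ be generated by all the subgroups $[H_{i_1},\dots,H_{i_s}]$ with $s\geq1$, $i_j\leq l$, and $\omega_{i_1}+\dots+\omega_{i_s}\geq t$. The $D_t$ are normal in $P$, and $[D_s,D_t]\leq D_{s+t}$ by the Three Subgroup Lemma. Since $H_t\leq D_t\leq H_{\lceil t/\omega\rceil}$, they are open and have trivial intersection. By the superadditivity of the weights,
\begin{equation}\label{e-gap}
D_t=H_l\leq K\qquad\text{for }\omega_{l-1}<t\leq\omega.
\end{equation}

Let $L=\bigoplus_{t\geq1}L_t$, where $L_t=D_t/D_{t+1}$, be the associated graded Lie ring; $P$ acts on it by graded automorphisms. It is generated by the images of the $H_i$ in $L_{\omega_i}$, $i\leq l$, and these images are quotients of $H_i/H_{i+1}$. Hence $L$ is a Lie algebra over $\mathbb F_p$, generated by the finite set $X$ that consists of
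\begin{itemize}
\item the images of $z_1,\dots,z_r$ in $L_1$, and
\item the images in $L_{\omega_i}$ of the commutators $[k,z_j]$, where $m<i\leq l$ and $k\in H_{i-1}$.
\end{itemize}
We shall show that $L$ is nilpotent. Then $L$ is finite, whence $H$ is finite, a contradiction.

Put $M=\bigoplus_{t\geq\omega}L_t$. By \eqref{e-gap} and the inequality $2\omega_{l-1}<\omega$, the complement $\bigoplus_{t<\omega}L_t$ is a subalgebra. Hence $M$ is the ideal generated by $X\cap L_\omega$, and so
\begin{equation}\label{e-span}
M\text{ is spanned by }X\cap L_\omega\text{ and all }[u,x],\ \ u\in M\text{ homogeneous},\ x\in X.
\end{equation}

For $t\geq\omega$, the group $V_t=D_t/D_{2t}$ is an abelian normal section within $K$, filtered by the images of $D_t,D_{t+1},\dots$. We say that an element of $\Z P$ has \emph{degree at least $s$} if it shifts the filtration of each $V_t$ by at least $s$ steps. Elements of $P$ have degree at least $0$. If $g_i\in D_{s_i}$ has image $\bar g_i$ in $L_{s_i}$, then $(g_1-1)\cdots(g_k-1)$ has degree at least $s=\sum s_i$, and for $t>s$ the induced map $L_t\to L_{t+s}$ is $\ad\bar g_1\cdots\ad\bar g_k$. Call an operator on $L$ \emph{negligible} if it vanishes on $L_t$ for all large $t$. In the associative algebra generated by $\ad L$ the negligible operators form an ideal. An element $y$ is ad-nilpotent as soon as some power of $\ad y$ is negligible.

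\begin{lemma}\label{l-gen}
Let $x\in X$, and let $u_1,\dots,u_j$ be homogeneous elements of $M$, where $0\leq j\leq3n$. Then the product, in any order, of $n$ factors $\ad x$ and the factors $\ad u_1,\dots,\ad u_j$ is negligible.
\end{lemma}

\begin{proof}
After conjugation we may assume that $x$ is the image of $z$, or of $[k,z]$ with $k\in H_{i-1}$. In the first case put $k=1$, $s=1$, $\eta=z-1$. In the second put $s=\omega_{i-1}$ and $\eta=(z-1)-(z^{\xi_0}-1)$. In both cases $k\in K\cap D_s$, $s\leq\omega$, and $\deg x\leq(p+1)s$.

Form $\Pi\in\Lambda$ from the given product by writing $\eta$ for $\ad x$ and $\xi_\nu-1$ for $\ad u_\nu$. By Lemma~\ref{l-ring}, $\Pi\in\mathfrak a^d+\mathfrak n$. So $\Pi$ is congruent modulo $\mathfrak n$ to an integral combination of monomials
$$
b_0(y_1-1)b_1\cdots(y_e-1)b_e,\qquad e\geq d,\quad b_\mu\in A,\quad y_\mu\in\{\xi_0^{\pm1},\xi_1^{\pm1},\dots\}.
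$$
Let $\varepsilon_\nu$ be the endomorphism of $\Lambda$ sending $\xi_\nu$ to $1$ and fixing $A$ and the other free generators. The operator $(1-\varepsilon_1)\cdots(1-\varepsilon_j)$ fixes $\Pi$ and preserves $\mathfrak n$. It fixes the monomials involving all of $\xi_1,\dots,\xi_j$ and kills the other monomials. Hence we may assume that only monomials of the former kind occur.

Substitute $k$ for $\xi_0$, a representative of $u_\nu$ for $\xi_\nu$ when $1\leq\nu\leq j$, and $1$ for the remaining generators. Every monomial then has degree at least
$$
\sum_\nu\deg u_\nu+(d-j)s\geq\sum_\nu\deg u_\nu+(p+2)ns>\sum_\nu\deg u_\nu+n\deg x.
$$
On the other hand, $z-z^k=z^k([k,z]-1)$ differs from $[k,z]-1$ by an element of degree at least $\deg x+1$, because $z^k\in D_1$. So in both cases the image of $\Pi$ induces the given product on $L_t$ for large $t$. This product is therefore negligible.
\end{proof}

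Call a homogeneous element $y\in M$ \emph{thick} if every product, in any order, of $n$ factors $\ad y$ and at most $2n$ further factors $\ad u$, with $u\in M$ homogeneous, is negligible. The notion is modelled on Kostrikin's thick sandwiches \cite{kos}. Thick elements are ad-nilpotent, and they span $M$ by \eqref{e-span} and Lemma~\ref{l-gen}.

\begin{lemma}\label{l-thick}
If $y$ and $y'$ are thick, then so is $[y,y']$.
\end{lemma}

\begin{proof}
We omit the symbol $\ad$. It suffices to consider a product of $n$ factors $y$, $n$ factors $y'$, and factors $u_1,\dots,u_j$ with $j\leq2n$. Move the $u_\nu$ to the left, beginning with the leftmost one, by the rule $vu=uv+[v,u]$. We get a sum of products, each ending in a product $v_1\cdots v_{2n}$ of $n$ factors of the form $[y,u_{\nu_1},u_{\nu_2},\dots]$ and $n$ factors of the form $[y',u_{\nu_1},u_{\nu_2},\dots]$, where each $u_\nu$ is used at most once. The factors of one of these two kinds, say the first, contain altogether at most $n$ of the $u_\nu$. Expand these factors and leave those of the second kind intact. Then $v_1\cdots v_{2n}$ becomes a combination of products of $n$ factors $y$ and at most $n+n$ further homogeneous elements of $M$. All these are negligible.
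\end{proof}

The element $a_1$ may act nontrivially on $L$, so the theorem on coset identities in \cite{wi-ze} does not apply directly. To eliminate this automorphism we count indecomposable permutations, a method of Razmyslov and Grishkov that was adapted to identities with automorphisms in \cite{bzs}.

\begin{lemma}\label{l-pi}
The Lie algebra $L$ satisfies a polynomial identity.
\end{lemma}

\begin{proof}
Since $L/M$ is nilpotent, it is enough to find an identity of $M$. Write $a=a_1$. Let $\mathcal F$ be the free Lie algebra over $\mathbb F_p$ on the symbols $y_i^{a^j}$, where $i\geq0$ and $j\in\Z/q\Z$, with the obvious action of $a$. Let $\mathcal T$ be the ideal of elements that vanish under all substitutions of elements of $M$ for the $y_i$.

For $h=k_0k_1\cdots k_{q-1}$ with $k_i\in K$ we have $h^{a^{q-1}}\cdots h^ah=(ah)^q=1$. Regard the left-hand side as a word $\rho$ in the symbols $k_i^{a^j}$ and apply Higman's linearization (see \cite{vl}): for $i=0,\dots,q-1$ in turn, replace $\rho$ by $\rho\cdot(\rho|_{k_i=1})^{-1}$. The resulting word still vanishes on $K$, and is a product of commutators each involving all the indices $0,\dots,q-1$. Its component of weight $q$ gives an element $\ell\in\mathcal T$ that is multilinear in these indices. Erasing the exponents $a^j$ turns the original word into $h^q$, which equals $1+(h-1)^q$ in the group algebra over $\mathbb F_p$. It therefore turns $\ell$ into the linearized Engel polynomial
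$$
E(y_0,\dots,y_{q-1})=\sum_{\sigma\in S_{q-1}}[y_0,y_{\sigma(1)},\dots,y_{\sigma(q-1)}].
$$

Take $y_i^{(j)}=y_i(a-1)^j$, $0\leq j<q$, as new free generators, and call the sum of the superscripts in a Lie monomial its \emph{height}. The automorphism $a$ fixes each monomial modulo monomials of greater height. Hence, for any monomials $Y_0,\dots,Y_{q-1}$, the element $E(Y_0,\dots,Y_{q-1})$ is congruent modulo $\mathcal T$ to a combination of monomials of greater height involving the same indices.

The space $W_N$ of elements multilinear in the indices $0,\dots,N$ is spanned by the monomials
\begin{equation}\label{e-mon}
[y_0^{(j_0)},y_{\tau_1}^{(j_1)},\dots,y_{\tau_N}^{(j_N)}],
\end{equation}
where $\tau=\tau_1\dots\tau_N$ is a permutation of $1,\dots,N$. Call $\tau$ \emph{$s$-decomposable} if some initial segment of it contains $s$ entries each of which exceeds all later entries of that segment. If $\tau$ is $(q-1)$-decomposable, then it has $q-1$ consecutive blocks, each beginning with its largest entry, such that these first entries decrease. Let $Y_1,\dots,Y_{q-1}$ be the simple commutators formed by the corresponding blocks of \eqref{e-mon}, and let $Y_0$ be the part of \eqref{e-mon} preceding them. Multiply $E(Y_0,\dots,Y_{q-1})$ by the remaining letters and expand. We obtain \eqref{e-mon} plus monomials of the same height with lexicographically smaller permutations. By induction, $W_N$ is spanned modulo $\mathcal T$ by at most $q^{N+1}h_{q-1}(N)$ monomials, where $h_s(N)$ is the number of permutations that are not $s$-decomposable.

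For $s\geq2$, a permutation $\alpha N\beta$ fails to be $s$-decomposable exactly when $\alpha$ is not $s$-decomposable and $\beta$ is not $(s-1)$-decomposable. So the series $f_s(t)=\sum_Nh_s(N)t^N/N!$ satisfy $f_1=1$, $f_s(0)=1$, and $f_s'=f_sf_{s-1}$. Thus $f_s=\exp\int_0^tf_{s-1}$ is an entire function for every $s$, and consequently $q^{N+1}h_{q-1}(N)<N!$ for large $N$. For such $N$ the $N!$ monomials $[y_0,y_{\tau_1},\dots,y_{\tau_N}]$ are linearly dependent modulo $\mathcal T$. This is a nontrivial identity of $M$.
\end{proof}

We can now complete the proof of the proposition. By Lemmas~\ref{l-thick} and~\ref{l-pi} and Theorem~\ref{t-z}, any finite set of thick elements generates a nilpotent subalgebra. Hence $M$ is locally nilpotent. If $y\in M$, then for large $j$ the derivation $(\ad y)^{p^j}$ kills the finite generating set $X$. So all elements of $M$ are ad-nilpotent on $L$.

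Now let $y\ne0$ be a commutator in elements of $X$ of degree $s=\omega_{i_1}+\omega_{i_2}+\dots<\omega$. It is represented by an element $g\in D_s\cap H_i$, where $i=i_1+i_2+\cdots$. Here $i<l$, since $y\neq0$, and so $s\leq\omega_i$. For $e=p^{l-i}$ we have $g^e\in H_l=D_\omega$, and $\omega>es$ by \eqref{e-weights}. The element $\theta=(g-1)^e-(g^e-1)$ lies in $p\Z P$, so by \eqref{e-exp} some power $\theta^j$ annihilates all the $V_t$. But $\theta^j$ differs from $(g-1)^{ej}$ by an element of degree at least $ejs+1$. Hence $(\ad y)^{ej}$ is negligible.

Thus all commutators in elements of $X$ are ad-nilpotent, and a second application of Theorem~\ref{t-z} shows that $L$ is nilpotent.
\end{proof}

\begin{proposition}\label{p-vn}
If {\rm (i)} and {\rm (ii)} hold, then $P$ is virtually nilpotent.
\end{proposition}

\begin{proof}
Let $C$ be the intersection of the centralizers of all elementary abelian normal sections of $P$ within $K$. If $q\geq n$ is a power of $p$, then $x^q\in C$ for $x\in a_iK$ by (ii). So $C$ is open by Proposition~\ref{p-fin} applied to $P/C$.

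Let $U=\Phi(C\cap K)$. If $V$ is an abelian normal section within $K$ with $p^2V=0$, then $C$ acts trivially on $V/pV$ and on $pV$. It therefore induces an elementary abelian group on $V$, and $U$ centralizes $V$. In a finite quotient of $P/U^{p^2}$, take a subgroup $V$ maximal among the abelian normal subgroups contained in the image $\bar U$ of $U$. Then $V=C_{\bar U}(V)=\bar U$. Hence $U'\leq U^{p^2}$, so the open subgroup $U$ is powerful. By \cite[Chapters~3 and~4]{ddms}, $P$ has a uniform open normal subgroup $W\leq K$.

Let $\mathfrak w$ be the Lie $\Z_p$-lattice of $W$. The $P$-module $\mathfrak w/p^j\mathfrak w$ is isomorphic to $W^{p^j}/W^{p^{2j}}$ for every $j$. So by (ii) all elements of $a_1K$ act unipotently on $\mathfrak w$. Let $\mathbf G$ be the Zariski closure of the image of $P$ in $GL(\mathfrak w\otimes\overline{\mathbb Q}_p)$. The closure of the image of $K$ contains the identity component $\mathbf G^\circ$. The image of $a_1$ lies in $\mathbf G^\circ$, being unipotent in characteristic $0$. Hence $\mathbf G^\circ$ is contained in the closure of the image of $a_1K$, so it is unipotent and therefore nilpotent. Since the kernel of the action of $W$ on $\mathfrak w$ is $Z(W)$, the result follows.
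\end{proof}

\section{Pronilpotent groups}\label{s-pn}

To apply Proposition~\ref{p-vn} we must fix $n$ before choosing the $d$-tuple. The next lemma shows that two elements suffice for this. All groups in it are abstract.

\begin{lemma}\label{l-fox}
For every $c$ there is $n=n(c)$ with the following property. Let $V$ be an abelian normal subgroup of a group, and let $a,b$ be elements of this group such that $\langle au,bv\rangle$ is nilpotent of class at most $c$ for all $u,v\in V$. Then $V(a-1)^n=0$.
\end{lemma}

\begin{proof}
Regard $V$ as a module for the free nilpotent group $B$ of class $c$ on $a,b$. For each word $\rho$ in two variables there are elements $\rho_1,\rho_2\in\Z B$ depending only on $\rho$ (its Fox derivatives) such that $\rho(au,bv)=\rho(a,b)\cdot(u\rho_1+v\rho_2)$. Let $I$ be the two-sided ideal generated by $\rho_1,\rho_2$ for all $\rho$ in the $(c+1)$-st term of the lower central series of the free group. Then $VI=0$, and it is enough to prove that $a-1$ is nilpotent modulo $I$. As the prime radical of a ring is nil, this will follow if $B$ has trivial image in every prime quotient $R$ of $\Z B/I$.

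Suppose that the image $\bar B$ is nontrivial, and take $1\ne z\in Z(\bar B)$. The ring $\Z B$ is Noetherian by Hall's theorem \cite[15.3.3]{rob}, and $z-1$ is a central non-zero-divisor in $R$. So $Q=R[(z-1)^{-1}]$ is a nonzero Noetherian ring. Form $\bar B\ltimes Q$, with $\bar B$ acting by right multiplication. For any $u,v\in Q$ the subgroup $S=\langle au,bv\rangle$ maps onto $\bar B$, and it is nilpotent since $QI=0$. On $S\cap Q$ the operator $z-1$ is both injective and nilpotent, so $S\cap Q=0$. Hence $S$ has a central element in the coset $zQ$. Since $z-1$ is invertible, this element equals $z^w$ for some $w\in Q$, and its centralizer is $\bar B^w$. Thus $S=\bar B^w$, which means that $(u,v)=(w(1-a),w(1-b))$.

We have obtained a homomorphism of left $Q$-modules from $Q$ onto $Q\oplus Q$. This is impossible for a nonzero Noetherian ring.
\end{proof}

\begin{proposition}\label{p-pn}
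If $G$ is a weakly Engel pronilpotent group, then $G/\zeta_c(G)$ has finite exponent for some $c$.
\end{proposition}

\begin{proof}
We first show that there are $e$ and $k$ such that
\begin{equation}\label{e-law}
\langle x^e,y^e\rangle\text{ is nilpotent of class at most }k\qquad\text{for all }x,y\in G.
\end{equation}
The group $G$ is locally nilpotent by Lemma~\ref{l-ln}. By Baire's theorem there are $a,b\in G$, an open normal subgroup $U$, and $c_0$ such that $\langle x,y\rangle$ has class at most $c_0$ for all $x\in aU$, $y\in bU$. If $p$ does not divide $|G:U|$, then both cosets project onto the Sylow $p$-subgroup of $G$, so all its $2$-generator subgroups have class at most $c_0$. Only finitely many primes remain, and in proving \eqref{e-law} we may assume that $G$ is a pro-$p$ group.

Let $n=n(c_0)$ be given by Lemma~\ref{l-fox}, and let $d=(p+5)n$. Baire's theorem applied to $(aU)^d$ yields $a_1,\dots,a_d\in aU$ and an open normal subgroup $U_1\leq U$ such that the groups $\langle x_1,\dots,x_d\rangle$ with $x_i\in a_iU_1$ have bounded class. In the pro-$p$ group of all functions $G\times G\to G$, let $P$ be generated by the constant functions $a_1,\dots,a_d,b$ and the two functions
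$$
\alpha\colon(x,y)\mapsto x^{|G:U_1|},\qquad\beta\colon(x,y)\mapsto y^{|G:U_1|}.
$$
Every function in $P$ is constant modulo $U_1$, so those with values in $U_1$ form an open normal subgroup $K$. Condition (i) of \S\,\ref{s-p} holds because it holds in each coordinate. For the same reason $\langle xu,bv\rangle$ has class at most $c_0$ whenever $x\in a_iK$ and $u,v\in K$, so (ii) holds by Lemma~\ref{l-fox}. By Proposition~\ref{p-vn}, $\langle\alpha^j,\beta^j\rangle$ is nilpotent for some $j\geq1$. This is \eqref{e-law}.

Nilpotent groups of class at most $k$ satisfy Mal'cev's semigroup law in two variables. Substituting $e$-th powers in it, we see that $G$ satisfies a nontrivial semigroup law. By a theorem of Burns, Macedo\'nska, and Medvedev \cite{bmm,bm}, a residually finite group with such a law has a nilpotent normal subgroup with quotient of finite exponent. It remains to apply Lemma~\ref{l-centre} to the closure of this subgroup.
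\end{proof}

\section{Profinite groups}\label{s-pf}

Throughout this section $G$ is a weakly Engel profinite group.

\begin{theorem}\label{t-pf}
The quotient $G/\zeta_c(G)$ has finite exponent for some $c$.
\end{theorem}

We begin with two consequences of Proposition~\ref{p-pn}. The first also follows from~\cite{exp}.

\begin{lemma}\label{l-per}
Every periodic section of $G$ has finite exponent.
\end{lemma}

\begin{proof}
A periodic profinite group involves only finitely many primes by Herfort's theorem \cite{her}, so we need only consider its Sylow subgroups. By Proposition~\ref{p-pn} the question reduces to nilpotent groups, and then to abelian groups, where Baire's theorem applies.
\end{proof}

\begin{lemma}\label{l-length}
For each prime $p$, the finite soluble sections of $G$ have bounded $p$-length.
\end{lemma}

\begin{proof}
By Proposition~\ref{p-pn} there are $c$ and a power $e$ of $p$ such that $P^e\leq\zeta_c(P)$ for a Sylow $p$-subgroup $P$ of any section of $G$. Let $S$ be a finite soluble section and let $V$ be the Frattini quotient of $O_{p',p}(S)/O_{p'}(S)$. Every $p$-element $y\in S$ satisfies $(y^e-1)^c=0$ on $V$, and so $y^{ep^c}\in C_S(V)=O_{p',p}(S)$. Now use the fact that the $p$-length of the soluble group $S/O_{p',p}(S)$ is bounded in terms of the exponent of its Sylow $p$-subgroup (\cite{ha-hi} for odd $p$, \cite{bry} for $p=2$).
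\end{proof}

We call a profinite group \emph{semisimple} if it is a Cartesian product of non-abelian finite simple groups.

\begin{lemma}\label{l-series}
Theorem~\ref{t-pf} holds if $G$ has a finite series of normal subgroups in which every factor is pronilpotent or semisimple.
\end{lemma}

\begin{proof}
For each factor $X$ of the series we find a normal subgroup $C_X$ such that $G/C_X$ is periodic and $C_X$ centralizes all chief factors of $G$ lying in $X$. In doing so we may assume that $X\leq G$.

Let $X$ be pronilpotent, with $X/\Phi(X)=\prod_pV_p$. By Lemma~\ref{l-primes}(b), there are only finitely many $p$ for which $G/C_G(V_p)$ is not a pro-$p$ group. Let $C_X$ be the intersection of the $C_G(V_p)$ over these $p$. Then $G/C_X$ is periodic by Lemma~\ref{l-primes}(a). For every $p$, the $p'$-elements of $C_X$ centralize $V_p$, and hence the Sylow $p$-subgroup of $X$. So $C_X$ induces a normal $p$-subgroup on each $p$-chief factor in $X$, and therefore acts trivially on it.

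Let $X=\prod_iT_i$ be semisimple, with simple factors $T_i$, and put $C_X=C_G(X)$. By Lemma~\ref{l-primes}(c) only finitely many primes divide the orders of the $T_i$. It is a well-known consequence of the classification and Zsigmondy's theorem that these orders are then bounded. Let $S=\prod_iS_i$ be a Sylow $2$-subgroup of $X$; all the $S_i$ are nontrivial, and $G=XN_G(S)$. By Lemma~\ref{l-primes}(a), each element of $N_G(S)$ has a positive power centralizing $S/\Phi(S)$, and this power normalizes every $T_i$. Hence each element of $G$ has a positive power normalizing every $T_i$, and a further power centralizes $X$.

The intersection $C$ of the subgroups $C_X$ has nilpotent image in every finite quotient of $G$. By Proposition~\ref{p-pn}, $C/\zeta_k(C)$ has finite exponent for some $k$, and $G/C$ has finite exponent by Lemma~\ref{l-per}. Now apply Lemma~\ref{l-centre} with $M=\zeta_k(C)$.
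\end{proof}

\begin{lemma}\label{l-height}
If $G$ is prosoluble, then it has finite Fitting height, that is, a finite series of characteristic subgroups with pronilpotent factors.
\end{lemma}

\begin{proof}
By Lemma~\ref{l-length} and the usual inverse limit argument \cite[Lemma~2]{wil83}, for each $p$ every section of $G$ has a finite characteristic series whose factors are pro-$p$ or pro-$p'$ groups. By induction on the number of primes, a section involving finitely many primes has finite Fitting height. The existence of these series also implies, just as for finite groups \cite[Lemma~1.2.5]{ha-hi}, that $O_{p',p}(G)$ is the centralizer of the Frattini quotient of $O_{p',p}(G)/O_{p'}(G)$. So $G/O_{p',p}(G)$ has finite exponent by Lemmas~\ref{l-primes}(a) and~\ref{l-per}. Consequently, for every finite set of primes $\sigma$, the quotient of $G$ by $O_{\sigma'}(G)=\bigcap_{p\in\sigma}O_{p'}(G)$ involves finitely many primes and has finite Fitting height.

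Suppose that $G$ has infinite Fitting height. Choose a finite quotient $\bar G$ of Fitting height at least $3$, and let $\sigma$ be the set of prime divisors of $|\bar G|$. A Hall $\sigma$-subgroup of $G$ contains a finitely generated subgroup $B$ that maps onto $\bar G$. Since $B$ has finite Fitting height, Lemmas~\ref{l-series} and~\ref{l-baer} show that some term $A_1$ of its lower central series is finite. By the choice of $\bar G$, the group $A_1$ is not nilpotent.

The finite soluble group $A_1$ acts coprimely on $O=O_{\sigma'}(G)$, which has infinite Fitting height by the first paragraph. By Thompson's theorem \cite{th}, in the profinite form \cite[Theorem~4.4]{ks-cright}, if $C_O(A_1)$ had finite Fitting height, then so would $O$. Hence we can repeat the construction with $C_O(A_1)$ in place of $G$, and so on. This produces pairwise commuting finite non-nilpotent subgroups $A_1,A_2,\dots$ of pairwise coprime orders. They generate their Cartesian product, contrary to Lemma~\ref{l-primes}(c).
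\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-pf}]
By \cite[Theorem~1.1(a)]{ks-length}, the nonsoluble length of a finite group is at most $2L+1$ if all its soluble subgroups have $2$-length at most $L$. So the finite quotients of $G$ have bounded nonsoluble length by Lemma~\ref{l-length}. Passing to the limit \cite[Lemmas~2 and~3]{wil83}, we obtain a finite series of normal subgroups of $G$ with prosoluble or semisimple factors. By Lemma~\ref{l-height} it can be refined to a series as in Lemma~\ref{l-series}.
\end{proof}

\section{Compact groups}\label{s-comp}

It remains to deal with the connected component $G_0$ of the identity. For the standard facts on compact groups used here, see \cite{h-m}.

\begin{lemma}\label{l-conn}
If $G$ is a weakly Engel compact group, then $G_0\leq Z(G)$.
\end{lemma}

\begin{proof}
The compact Lie quotients of $G$ separate its points, so we may assume that $G$ is a Lie group. Let $T$ be a maximal torus of $G_0$ and let $y\in N_G(T)$. Since $N_G(T)/T$ is finite, Lemma~\ref{l-mod}(c) shows that $y$ centralizes $T^f$ for some $f\geq1$. But $T^f=T$. So the Weyl group of $G_0$ is trivial, whence $G_0=T$, and then $G=N_G(T)$ centralizes $G_0$.
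\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
The group $G/G_0$ is profinite. By Theorem~\ref{t-pf} and Lemma~\ref{l-conn}, $G/\zeta_c(G)$ has finite exponent for some $c$.

We show by induction on $c$ that $N=\gamma_{c+1}(G)$ then has finite exponent; it is locally finite by \cite{ze92}. The case $c=0$ is trivial. For $c\geq1$ put $X=\gamma_c(G)Z(G)$. By induction $X/Z(G)$ is locally finite of some finite exponent $e$. Mann \cite{mann} proved that if the central quotient of a group is locally finite of finite exponent, then the derived subgroup has finite exponent. So $X'$ has finite exponent. Modulo $X'$ we have $[x,g]^e\equiv[x^e,g]=1$ for $x\in X$ and $g\in G$. Hence $N=[X,G]$ has finite exponent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-equiv}]
The implications (d)$\Rightarrow$(a)$\Rightarrow$(b) are clear, and (b)$\Rightarrow$(c) is Theorem~\ref{t-main}. Assume (c). Then (c) also holds for the compact group of all functions $G\times G\to G$, and for its subgroup $B$ generated by the two projections $\alpha,\beta$. By Lemma~\ref{l-baer} the subgroup $\gamma_{c+1}(B)$ is finite. Hence $[\alpha,{}_m\beta]=[\alpha,{}_n\beta]$ for some $m<n$, which is (d).
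\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-finite}]
Part (a) follows from Theorem~\ref{t-main} and Lemma~\ref{l-baer}. In part (b), the main theorems of \cite{ks-cright,ks-cleft} provide a finite normal subgroup $N$ such that $G/N$ is locally nilpotent. By Corollary~\ref{c-equiv} there is $m$ such that every Engel sequence in $G$ is periodic from its $m$-th term on. Each of these sequences eventually stays in $N$, so its $m$-th term already belongs to $N$.
\end{proof}

\end{document}
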